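\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Cartan rigidity for lattices in buildings]{Cartan rigidity without approximation properties,\\ and lattices in buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\one}{\widehat{1}}
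\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\begin{document}

\begin{abstract}
Let $\G$ be a lattice in an arbitrary thick, locally finite building. We prove that for every free ergodic probability measure preserving action $\G\curvearrowright X$, the $\mathrm{II}_1$ factor $L^\infty(X)\rtimes\G$ has a unique Cartan subalgebra up to unitary conjugacy. This covers Kac--Moody lattices, among which are finitely presented simple Kazhdan groups, and the non-linear lattices of exotic affine buildings. The result follows from a general criterion, in which weak amenability is replaced by a combinatorial condition on products in the group.
\end{abstract}
\maketitle

\section{Introduction}

Ozawa and Popa \cite{OP} found the first $\mathrm{II}_1$ factors with exactly one Cartan subalgebra up to unitary conjugacy: the crossed products of free ergodic profinite actions of free groups. Popa and Vaes removed the assumption of profiniteness and extended the result to non-elementary hyperbolic groups \cite{PV1,PV2}. A group $\G$ is called \emph{Cartan-rigid} if $L^\infty(X)\rtimes\G$ has a unique Cartan subalgebra for every free ergodic probability measure preserving (p.m.p.) action. For such groups, isomorphism of the factors amounts to orbit equivalence of the actions \cite{FM}. Popa and Vaes conjectured that every group with a non-zero $\ell^2$-Betti number is Cartan-rigid.

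The proofs in \cite{OP,PV1,PV2} have two halves. The first uses weak amenability of $\G$ to show that amenable subalgebras are \emph{weakly compact}. The second uses a deformation or a boundary of $\G$ to locate the weakly compact subalgebras. Boutonnet, Ioana and Peterson \cite{BIP} extended the second half to \emph{properly proximal} groups, a class which contains many groups of higher rank (see also \cite{HHL,OTY}). They deduced that properly proximal, weakly amenable groups are Cartan-rigid. The first half, however, breaks down in higher rank. For instance, cocompact lattices in $\tilde A_2$-buildings are not weakly amenable \cite{LSW}. The uniqueness theorems which do without weak amenability of the whole group, such as those for free products \cite{Io} and for certain relatively hyperbolic groups \cite{CTY}, rely on negative curvature.

In this paper we carry out the first half with no approximation property and no negative curvature. We assume instead that $\G$ has a \emph{marker system} (Definition \ref{marker}). Roughly, this is a random element $s\in\G$ which can usually be inserted between given elements $g$ and $k$ in such a way that the product $gsk$ determines $g$ up to subexponential ambiguity.

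By a \emph{lattice in a building} we mean a group $\G$ acting by automorphisms, not necessarily type-preserving, on a thick, locally finite building of finite rank, with finite chamber stabilizers $\G_c$ and with $\sum_c|\G_c|^{-1}<\infty$. The sum runs over representatives of the orbits of chambers. The Coxeter group of the building may be reducible and of any type, and $\G$ may be the full automorphism group.

\begin{thm*}
Let $\G$ be a properly proximal group which has a marker system. Let $\G\curvearrowright B$ be a trace preserving action on a finite von Neumann algebra, and put $M=B\rtimes\G$. If $A\subset M$ is regular and amenable relative to $B$, then $A$ embeds into $B$ inside $M$.

Every lattice in a building is properly proximal and has a marker system.
\end{thm*}

Embedding is meant in the sense of Popa \cite{Po2}. Taking $B$ abelian, we obtain the main application.

\begin{cor*}
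If $\G$ is an infinite lattice in a building and $\G\curvearrowright X$ is any free ergodic p.m.p.\ action, then every Cartan subalgebra of $L^\infty(X)\rtimes\G$ is unitarily conjugate to $L^\infty(X)$.
\end{cor*}

Besides lattices in $p$-adic groups, this applies to two families which are not linear. The first consists of the cocompact lattices in exotic $\tilde A_2$-buildings \cite{BCL}. The second comes from Kac--Moody groups over sufficiently large finite fields, which are lattices in the product of their two buildings \cite{Re} and give rise to infinite, finitely presented, simple groups with property (T) \cite{CR}. Thus there are Cartan-rigid groups with all of these properties. Being simple, they are neither linear nor acylindrically hyperbolic.

The trivial action gives the analogue of \cite[Corollary 2]{OP}, with no assumption on the other tensor factor.

\begin{cor*}
If $\G$ is an infinite lattice in a building, then $B\vt L(\G)$ has no Cartan subalgebra, for any finite von Neumann algebra $B$.
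\end{cor*}

Combining Corollary 1 with Gaboriau's work \cite{Ga}, we get isomorphism invariants.

\begin{cor*}
Let $\G\curvearrowright X$ be as in Corollary $1$, and let $\Lambda\curvearrowright Y$ be a free ergodic p.m.p.\ action of any countable group. If $L^\infty(X)\rtimes\G\cong(L^\infty(Y)\rtimes\Lambda)^t$, then the actions are stably orbit equivalent and $\beta_n^{(2)}(\G)=t^{-1}\beta_n^{(2)}(\Lambda)$ for all $n$. In particular, $L^\infty(X)\rtimes\G$ has trivial fundamental group whenever some $\ell^2$-Betti number of $\G$ is finite and non-zero.
\end{cor*}

The last condition holds, for example, for all cocompact $\tilde A_2$-lattices, since their Euler characteristic is positive. Corollary 1 confirms the Popa--Vaes conjecture for lattices in buildings. We do not settle the conjecture in general. Also, unlike the main theorem of \cite{OP}, ours requires $A$ to be regular.

We now outline the proof. The difficulty is that a unitary normalizing $A$ has an infinite Fourier expansion, with no control on its tail. We replace such unitaries by finitely supported approximants and measure the loss on an exponential scale. By self-adjointness, a random product of $m$ approximants keeps a correlation of about $(1-\delta)^m$ with the true product, where $\delta$ is as small as we like. On the other hand, the markers bound this correlation in terms of the $m$-th power of a second averaging operator. To use the markers we insert a random walk on $\G$, and regularity of $A$ allows us to undo it from the right by normalizing unitaries. Taking $m$-th roots removes all subexponential factors and shows that the second operator has norm close to $1$ (Theorem \ref{key}). This yields weak compactness, and proper proximality finishes the proof.

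Several ingredients are borrowed. The Hilbert space on which the second operator acts is modelled on the one in \cite{PV1}, and the last step follows \cite{OP,BIP}. Removing subexponential factors by a spectral radius computation goes back to Cowling, Haagerup and Howe \cite{CHH}. Marker systems are inspired by the Schottky sets used for random walks on hyperbolic spaces \cite{Go}. For affine buildings and in the presence of rank one isometries, proper proximality was studied in \cite{HHL}.

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:markers} proves the key estimate, and Section \ref{sec:main} deduces the first assertion of the Theorem and the corollaries. Section \ref{sec:buildings}, which is independent of the operator algebraic arguments, proves the second assertion.

\section{Preliminaries}\label{sec:prelim}

\subsection{Crossed products}
Groups are countable and von Neumann algebras have separable predual. Let $(M,\tau)=B\rtimes\G$, with canonical unitaries $u_g$. We denote by $M_0$ the $*$-algebra of finite sums $x=\sum x_gu_g$ with $x_g\in B$, and for $K\subset\G$ we put $x^K=\sum_{g\in K}x_gu_g$. On $H=L^2(M)$ we write
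\[
L_x\xi=x\xi,\qquad R_y\xi=\xi y^*,\qquad L_g=L_{u_g}.
\]
Thus $R_yR_{y'}=R_{yy'}$.

A von Neumann subalgebra $A\subset M$ is \emph{regular} if its normalizer $\GG=\{v\in\U(M):vAv^*=A\}$ generates $M$. In this case, by Kaplansky's theorem, the unit balls of $M_0$ and of the linear span of $\GG$ are both $\|\cdot\|_2$-dense in the unit ball of $M$.

Following \cite[Section 2.2]{OP}, $A$ is \emph{amenable relative to $B$} if there is an $A$-central state on $\ip{M,e_B}$ which restricts to $\tau$ on $M$. Every amenable $A$ has this property.

We write $A\preceq_MB$ if $A$ embeds into $B$ inside $M$. By \cite[Theorem 2.1 and Corollary 2.3]{Po2}, this holds as soon as there is a finite set $K\subset\G$ with
\begin{equation}\label{eq:popa}
\inf_{u\in\U(A)}\ \sum_{g\in K}\|E_B(uu_g^*)\|_2>0 .
\end{equation}

\subsection{Standard forms}
Let $\DD$ be a von Neumann algebra with standard form $(L^2(\DD),J,L^2(\DD)_+)$; see \cite[Chapter IX]{Ta}. The next lemma is a case of the maximality of the geometric mean of two positive forms \cite{PW}.

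\begin{lem}\label{mean}
Let $a,b\in L^2(\DD)_+$, and let $\psi$ be a linear functional on $\DD$ such that $|\psi(d)|^2\le N\|da\|^2$ and $|\psi(d)|^2\le N\|d^*b\|^2$ for all $d\in\DD$. Then $|\psi(d)|^2\le N\ip{dJdJa,b}$ for all $d\in\DD$.
\end{lem}

\begin{proof}
Adding a small faithful normal positive functional to the functionals represented by $a$ and $b$ preserves the hypotheses. By the Powers--St{\o}rmer inequality, we may therefore assume that $a$ and $b$ are cyclic and separating.

Let $\Delta$ be the relative modular operator, so that $\DD a$ is a core for $\Delta^{1/2}$ and $\Delta^{1/2}da=Jd^*b$. There are vectors $h,h'$ of norm at most $N^{1/2}$ with $\psi(d)=\ip{da,h}=\ip{\Delta^{1/2}da,h'}$. Hence $\Delta^{1/2}h'=h$ and $\psi(d)=\ip{\Delta^{1/4}da,\Delta^{1/4}h'}$. Now $\|\Delta^{1/4}h'\|^2=\ip{h,h'}\le N$, while $\|\Delta^{1/4}da\|^2=\ip{dJdJa,b}$.
\end{proof}

\subsection{Proper proximality}
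The group $\G$ acts on $(\ell^\infty(\G)/c_0(\G))^{**}$ by left and by right translations. It is \emph{properly proximal} if there is no left-invariant state on the subalgebra of right-invariant elements. This is one of the equivalent definitions in \cite[Section 4]{BIP}. An infinite properly proximal group is non-amenable.

\section{Markers and weak compactness}\label{sec:markers}

\begin{defn}\label{marker}
A \emph{marker system} on $\G$ consists of a finite probability space $(\TT,p)$ with a measure preserving involution $t\mapsto\bar t$, elements $s_t\in\G$ with $s_{\bar t}=s_t^{-1}$, and subsets $F_t\subset\G$, such that the following hold.
\begin{enumerate}
\item For every $g\in\G$, one has $p(\{t:g\in F_t\})\ge3/4$.
\item For every $t\in\TT$ and every finite set $S\subset\G$, as $r\to\infty$,
\[
\sup_{h\in\G}\big|\{g\in F_t\cap S^r:\ h\in g\,s_tF_{\bar t}^{-1}\}\big|\le e^{o(r)} .
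\]
\end{enumerate}
\end{defn}

For example, in a non-abelian free group of finite rank, let $s_t$ be uniformly distributed on the generators and their inverses, and let $F_t$ consist of the reduced words not ending in $s_t^{-1}$. The elements counted in (2) are then initial segments of $h$.

A majority vote makes the error in (1) exponentially small. For $\bt=(t_1,\dots,t_n)\in\TT^n$, put $s_\bt=s_{t_1}\cdots s_{t_n}$ and $\bar\bt=(\bar t_n,\dots,\bar t_1)$, and define
\[
F_\bt=\{g: g\,s_{t_1}\cdots s_{t_{i-1}}\in F_{t_i}\text{ for more than $n/2$ indices }i\},\qquad
D_\bt=F_{\bar\bt}^{-1}.
\]
We give $\TT^n$ the product measure.

\begin{lem}\label{vote}
For each $g\in\G$, the events $g\notin F_\bt$ and $g\notin D_\bt$ have probability at most $e^{-n/8}$. If $S\subset\G$ is finite and $m=O(n)$, then, uniformly in $\bt\in\TT^n$,
\[
\sum_{g\in F_\bt\cap S^m}1_{g s_\bt D_\bt}\le e^{o(n)} .
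\]
\end{lem}

\begin{proof}
Given $t_1,\dots,t_{i-1}$, the $i$-th condition in the definition of $F_\bt$ holds with probability at least $3/4$. So the number of successes stochastically dominates a binomial variable with parameters $n$ and $3/4$. The first assertion follows from Hoeffding's inequality, since $\bar\bt$ has the same law as $\bt$.

For the second, enlarge $S$ to contain $1$ and all $s_t$. Suppose that $h=gs_\bt k$ with $g\in F_\bt\cap S^m$ and $k\in D_\bt$. Two majorities intersect, so for some $i$ we have both
\[
g'=g\,s_{t_1}\cdots s_{t_{i-1}}\in F_{t_i}\cap S^{m+n}
\quad\text{and}\quad
s_{t_{i+1}}\cdots s_{t_n}k\in F_{\bar t_i}^{-1}.
\]
Thus $h\in g's_{t_i}F_{\bar t_i}^{-1}$. There are $n$ choices for $i$ and, given $h$ and $i$, at most $e^{o(m+n)}$ choices for $g'$. These determine $g$.
\end{proof}

\subsection{Two representations}
For the rest of this section, $\G$ has a marker system, and $A\subset M=B\rtimes\G$ is regular and amenable relative to $B$, with normalizer $\GG$.

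Let $\DD\subset\B(H)$ be the von Neumann algebra generated by $L_B$ and $R_A$. It carries commuting actions $\sigma_g=\Ad L_g$ of $\G$ and $\theta_v=\Ad R_v$ of $\GG$. We use the same letters for their canonical unitary implementations on $L^2(\DD)$. For $\xi\in H$, let $[\xi]\in L^2(\DD)_+$ be the vector representing the functional $d\mapsto\ip{d\xi,\xi}$ on $\DD$. Then
\begin{equation}\label{eq:cov}
[L_gR_v\xi]=\sigma_g\theta_v[\xi].
\end{equation}

Let $\NN_0$ be the algebraic crossed product of $\DD$ by $\sigma$. It contains $M_0$, and $R_A$ commutes with $M_0$ in $\NN_0$. Each $\theta_v$ extends to an automorphism of $\NN_0$ fixing $M_0$. The algebra $\NN_0$ acts on $H$, with $u_g$ acting as $L_g$. It also acts on the standard Hilbert space of $\DD\rtimes\G$,
\[
\LL=L^2(\DD)\otimes\ell^2(\G),\qquad d\mapsto d\otimes1,\qquad u_g\mapsto\sigma_g\otimes\lambda_g ,
\]
whose conjugation is $J(\xi\otimes\delta_h)=\sigma_h^{-1}J\xi\otimes\delta_{h^{-1}}$. The restriction of this representation to $M_0$ is isometric for the norm of $M$. The unitaries $U_v=\theta_v\otimes1$ commute with $J$ and implement $\theta_v$ on $\NN_0$.

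A \emph{step} is a pair $k=(X,v)$, where $v\in\GG$ and $X\in\NN_0$ is a convex combination of elements $xR_a$ with $x\in M_0$, $\|x\|\le1$ and $a\in\U(A)$. Steps form a $*$-semigroup under
\[
(X,v)(X',v')=(X\theta_v(X'),vv'),\qquad (X,v)^*=(\theta_v^{-1}(X^*),v^*),
\]
with unit $1=(1,1)$. This semigroup has two $*$-representations by contractions:
\[
k_H=XR_v\ \text{ on }H,\qquad k_\LL=X\,JXJ\,U_v\ \text{ on }\LL .
\]
If $X=\sum_gX_gu_g$ and $a,b\in L^2(\DD)_+$, then
\begin{equation}\label{eq:coef}
\ip{k_\LL(a\otimes\delta_1),b\otimes\delta_1}=\sum_g\ip{X_gJX_gJ\sigma_g\theta_va,\,b},
\end{equation}
and every term of the sum is non-negative.

\subsection{Using relative amenability}
Call a unital positive map $\Phi\colon\ell^\infty(\G)\to\B(H)$ \emph{admissible} if its range commutes with $\DD$ and $L_g\Phi(D)L_g^*=\Phi(gD)$ for all $g\in\G$ and $D\subset\G$. Here $\Phi(D)$ stands for $\Phi(1_D)$. If $\Phi$ is admissible and $v\in\GG$, then $R_v\Phi(\cdot)R_v^*$ is admissible too.

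Admissible maps exist. Indeed, let $\psi$ be an $A$-central state on $\ip{M,e_B}$ extending $\tau$, and define
\[
\ip{\Phi(f)\widehat x,\widehat y}=\psi\Big(y^*\Big(\sum_gf(g)u_ge_Bu_g^*\Big)x\Big),\qquad x,y\in M .
\]
This map is unital and positive because $\psi|_M=\tau$. It is covariant and commutes with $L_B$ because the same is true of $f\mapsto\sum f(g)u_ge_Bu_g^*$. It commutes with $R_A$ because $\psi$ is $A$-central.

\begin{lem}\label{shadow}
Let $\Phi,\Phi'$ be admissible, let $K\subset\G$ be finite, and let $D,D'\subset\G$. Let $d_g\in\DD$ for $g\in K$, and let $\xi,\eta\in H$ have norm at most $1$.
\begin{enumerate}
\item If $\sum_{g\in K}1_{gD}\le N$, then
\[
\Big\|\sum_{g\in K}d_gL_g\Phi(D)\xi\Big\|^2\le N\sum_{g\in K}\|d_gL_g\xi\|^2 .
\]
\item If moreover $\sum_{g\in K}1_{g^{-1}D'}\le N$, then
\[
\Big|\sum_{g\in K}\ip{d_gL_g\Phi(D)\xi,\Phi'(D')\eta}\Big|^2\le N\sum_{g\in K}\ip{d_gJd_gJ[L_g\xi],[\eta]} .
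\]
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in H$ we have
\[
|\ip{d_gL_g\Phi(D)\xi,z}|=|\ip{\Phi(gD)d_gL_g\xi,z}|\le\|d_gL_g\xi\|\,\ip{\Phi(gD)z,z}^{1/2}.
\]
Since $\sum_g\Phi(gD)\le N$, the Cauchy--Schwarz inequality gives (1).

For (2), regard the sum on the left as a linear functional $\psi$ of $d=(d_g)\in\bigoplus_K\DD$. By (1), $|\psi(d)|^2\le N\sum_g\|d_g[L_g\xi]\|^2$. With $\xi'=\Phi(D)\xi$, we also have
\[
|\ip{d_gL_g\xi',\Phi'(D')\eta}|=|\ip{\xi',\Phi'(g^{-1}D')L_g^*d_g^*\eta}|\le\ip{\Phi'(g^{-1}D')\xi',\xi'}^{1/2}\|d_g^*\eta\| .
\]
Hence $|\psi(d)|^2\le N\sum_g\|d_g^*[\eta]\|^2$. Now apply Lemma \ref{mean} to the algebra $\bigoplus_K\DD$.
\end{proof}

\subsection{The key estimate}
The point of the next theorem is that the constant does not depend on the steps.

\begin{thm}\label{key}
There is a constant $C$ with the following property. Let $\rho$ be a finitely supported probability measure on the set of steps, invariant under $k\mapsto k^*$ and with $\rho(1)\ge1/2$. Then the positive contractions $T_H=\sum\rho(k)k_H$ and $T_\LL=\sum\rho(k)k_\LL$ satisfy
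\[
1-\|T_\LL\|\le C\big(1-\ip{T_H\one,\one}\big).
\]
\end{thm}

\begin{proof}
\emph{Choice of the constant.} Fix an admissible map $\Phi$. Choose contractions $y_t$ in the linear span of $\GG$, with $y_{\bar t}=y_t^*$ and $y_t$ close to $u_{s_t}$ in $\|\cdot\|_2$. Then
\[
V=\sum_tp(t)L_{s_t}R_{y_t}
\]
is a self-adjoint contraction on $H$, and $\ip{V\one,\one}$ is close to $1$. We make the approximation so good that the spectral projection $q$ of $V$ for the interval $[e^{-1/200},1]$ satisfies $\|\one-q\one\|\le1/3$. Choose $\Lambda\ge1$ such that each $y_t$ is a linear combination of elements of $\GG$ whose coefficients have total modulus at most $\Lambda$. We will show that
\[
C=2304\,(2\log\Lambda+1/32)
\]
works. Since $C\ge18$, it suffices to prove that $1-\|T_\LL\|\le C\delta$ whenever $0<\delta\le1/18$ and $1-\ip{T_H\one,\one}\le\delta$.

For $n\ge1$ put
\[
m=\Big\lfloor\frac n{1152\,\delta}\Big\rfloor,\qquad \zeta=V^n\one=\E\,L_{s_\bt}R_{y_\bt}\one,\qquad P_n=\ip{T_H^m\zeta,\zeta}.
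\]
Here $\bt\in\TT^n$ is random and $y_\bt=y_{t_1}\cdots y_{t_n}$. Note that $\zeta$ is an element of $M$ of operator norm at most $1$. We estimate $P_n$ from below and from above.

\emph{Lower bound.} Let $q'$ be the spectral projection of $T_H$ for $[1-9\delta,1]$. Then $\|\one-q'\one\|\le1/3$, and so $\ip{q\one,q'\one}\ne0$. Let $\omega$ be the complex measure on $[-1,1]$ given by $\int f\,d\omega=\ip{f(V)\one,q'\one}$. It gives non-zero mass to $[e^{-1/200},1]$.

If we had $|\int t^n\,d\omega(t)|\le e^{-n/128}$ for all large $n$, the Cauchy transform of $\omega$ would extend holomorphically to $\{|z|>e^{-1/128}\}$. By Stieltjes inversion, $\omega$ would vanish on $(e^{-1/128},1]$, which is false. Therefore $\|q'\zeta\|\ge|\ip{\zeta,q'\one}|\ge e^{-n/128}$ for infinitely many $n$. Since $T_H\ge0$ and $(1-9\delta)^m\ge e^{-18\delta m}\ge e^{-n/64}$, we obtain
\begin{equation}\label{eq:lower}
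P_n\ge(1-9\delta)^m\|q'\zeta\|^2\ge e^{-n/32}\quad\text{for infinitely many }n .
\end{equation}

\emph{Upper bound.} Write each step in the support of $\rho$ using a fixed convex combination, and expand $T_H^m$. This gives $T_H^m=\E\,L_xR_w$, where $w\in\GG$ and the contraction $x\in M_0$ are random, and $x$ is supported in $S^m$ for a finite symmetric set $S\subset\G$ depending only on $\rho$. Let $\bt,\bt'\in\TT^n$ be independent of each other and of $(x,w)$. Put $\e=e^{-n/16}$, and let $1\le N\le e^{o(n)}$ be an upper bound for the sums in Lemma \ref{vote}. Define vectors of norm at most $1$ by
\[
\zeta_\bt=L_{s_\bt}R_{y_\bt}\Phi(D_\bt)\one=R_{y_\bt}\Phi(s_\bt D_\bt)L_{s_\bt}\one .
\]
By Lemma \ref{vote} we have $\E\,\Phi(\G\setminus D_\bt)\le\e^2$, and hence
\begin{equation}\label{eq:zeta}
\|\zeta-\E\,\zeta_\bt\|\le\E\,\|\Phi(\G\setminus D_\bt)\one\|\le\e .
\end{equation}
The same lemma shows that for every $x'\in M_0$,
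\begin{equation}\label{eq:cut}
\E\,\|x'^{\,\G\setminus F_\bt}\|_2\le\e\|x'\|_2,\qquad \E\,\|x'^{\,\G\setminus F_{\bt'}^{-1}}\|_2\le\e\|x'\|_2 .
\end{equation}

We make four replacements in $P_n=\E\ip{L_xR_w\zeta,\zeta}$. First we replace the left-hand copy of $\zeta$ by $\zeta_\bt$, at a cost of at most $\e$ by \eqref{eq:zeta}. Next we replace $x$ by $x^{F_\bt}$. Since $\zeta$ is a contraction in $M$, we have $|\ip{L_{x'}\xi,\zeta}|\le\|x'\|_2\|\xi\|$ for all $x'\in M_0$ and $\xi\in H$. So by \eqref{eq:cut} this also costs at most $\e$.

For every subset $K\subset F_\bt$, Lemma \ref{shadow}(1) gives
\[
\|L_{x^K}R_w\zeta_\bt\|\le\|L_{x^K}\Phi(s_\bt D_\bt)L_{s_\bt}\one\|\le N^{1/2}\|x^K\|_2 .
\]
Thus we may replace the right-hand copy of $\zeta$ by $\zeta_{\bt'}$, at a cost of at most $N^{1/2}\e$. Finally we replace $x^{F_\bt}$ by $x^K$, where
\[
K=S^m\cap F_\bt\cap F_{\bt'}^{-1}.
\]
By the last inequality and \eqref{eq:cut}, this again costs at most $N^{1/2}\e$. Altogether,
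\begin{equation}\label{eq:four}
P_n\le4N^{1/2}\e+\big|\E\ip{L_{x^K}R_w\zeta_\bt,\zeta_{\bt'}}\big| .
\end{equation}

Fix $\bt$ and $\bt'$. Regroup the expansion of $T_H^m$ according to the product $k=(X,v)$ of the $m$ steps. Since $R_A$ commutes with $M_0$,
\[
\E_{(x,w)}L_{x^K}R_w=\E_k\sum_{g\in K}X_gL_gR_v .
\]
Now expand $y_\bt$ and $y_{\bt'}$ as linear combinations of elements $v_1$ and $v_2$ of $\GG$, respectively. The products of the coefficients have total modulus at most $\Lambda^{2n}$. For fixed $v_1$ and $v_2$, put $\xi=R_{v_1}L_{s_\bt}\one$ and $\eta=R_{v_2}L_{s_{\bt'}}\one$. These unit vectors do not depend on $k$. The corresponding term is
\[
\E_k\sum_{g\in K}\ip{X_gL_g\Phi_1(s_\bt D_\bt)R_v\xi,\ \Phi_2(s_{\bt'}D_{\bt'})\eta},
\]
where $\Phi_1=R_{vv_1}\Phi(\cdot)R_{vv_1}^*$ and $\Phi_2=R_{v_2}\Phi(\cdot)R_{v_2}^*$ are admissible.

Both hypotheses of Lemma \ref{shadow}(2) hold, because $K\subset F_\bt\cap S^m$ and $K^{-1}\subset F_{\bt'}\cap S^m$. By that lemma, \eqref{eq:cov} and \eqref{eq:coef}, the modulus of this term is at most
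\[
N^{1/2}\,\E_k\ip{k_\LL([\xi]\otimes\delta_1),[\eta]\otimes\delta_1}^{1/2}
\le N^{1/2}\ip{T_\LL^m([\xi]\otimes\delta_1),[\eta]\otimes\delta_1}^{1/2}.
\]
Substituting into \eqref{eq:four}, we get
\begin{equation}\label{eq:upper}
P_n\le4N^{1/2}e^{-n/16}+N^{1/2}\Lambda^{2n}\|T_\LL\|^{m/2}.
\end{equation}

\emph{Conclusion.} Since $N\le e^{o(n)}$, the first term in \eqref{eq:upper} is negligible compared with \eqref{eq:lower}. Taking $n$-th roots along the subsequence in \eqref{eq:lower} gives
\[
e^{-1/32}\le\Lambda^2\|T_\LL\|^{1/(2304\delta)}.
\]
Hence $1-\|T_\LL\|\le-\log\|T_\LL\|\le C\delta$.
\end{proof}

We can now state the form of weak compactness that we need. Compare \cite[Theorem 3.5]{OP} and \cite[Theorem 5.1]{PV1}.

\begin{prop}\label{state}
There is a state $\p$ on $\B(\LL)$ whose GNS vector $\xi$ has the following properties, with $C$ as in Theorem $\ref{key}$. In $(2)$ and $(3)$, $x$ ranges over the unit ball of $M_0$.
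\begin{enumerate}
\item $\|x\xi\|\le C^{1/2}\|x\|_2$ for all $x\in M_0$.
\item If $v\in\GG$ and $\|x-v\|_2\to0$, then $\|x\,JxJ\,U_v\xi-\xi\|\to0$.
\item If $u\in\U(A)$ and $\|x-u\|_2\to0$, then $\|xR_u\xi-\xi\|\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
For a step $k$, consider the self-adjoint operator
\[
h_k=C\big(1-\Re\ip{k_H\one,\one}\big)-\big(1-\tfrac12(k_\LL+k_\LL^*)\big)\in\B(\LL).
\]
Given a finitely supported probability measure $\rho_0$ on steps, let $\rho_0^*$ be its image under $k\mapsto k^*$, and apply Theorem \ref{key} to $\frac12\delta_1+\frac14(\rho_0+\rho_0^*)$. It shows that the spectrum of $\sum\rho_0(k)h_k$ meets $[0,\infty)$. So the convex hull of the $h_k$ is disjoint from the open convex cone of negative invertible operators. By the Hahn--Banach theorem, there is a state $\p$ with $\p(h_k)\ge0$ for all $k$. In other words,
\begin{equation}\label{eq:state}
1-\Re\p(k_\LL)\le C\big(1-\Re\ip{k_H\one,\one}\big)\quad\text{for every step }k .
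\end{equation}

If $y\in M_0$ and $0\le y\le1$, the step $k=(1-y,1)$ satisfies $k_\LL\le1-y$. So \eqref{eq:state} gives $\p(y)\le C\tau(y)$, which proves (1).

For the step $k=(x,v)$ we have $\ip{k_H\one,\one}=\tau(xv^*)\to1$, which proves (2).

For (3), take $k=(X,1)$ with $X=\frac12(1+xR_u)$. Then $\ip{k_H\one,\one}\to1$, and so $\|X\xi\|\ge\Re\p(k_\LL)\to1$. The parallelogram law gives (3).
\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}\label{main}
Let $\G$ be properly proximal and have a marker system. If $A\subset M=B\rtimes\G$ is regular and amenable relative to $B$, then $A\preceq_MB$.
\end{thm}

\begin{proof}
We work in the GNS representation of the state given by Proposition \ref{state}. Let $\mathcal C$ be the commutant, in this representation, of $JM_0J$ and of all the $U_v$. It contains $M_0$. We claim that
\begin{equation}\label{eq:central}
\ip{Yx\xi,\xi}=\ip{xY\xi,\xi}\qquad\text{for all }Y\in\mathcal C\text{ and }x\in M_0 .
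\end{equation}
Fix $Y$. By Proposition \ref{state}(1), the difference of the two sides extends to a bounded linear functional of $x\in L^2(M)$. Since $A$ is regular, it suffices to show that this functional vanishes at each $v\in\GG$.

Let $x\to v$ in $\|\cdot\|_2$ within the unit ball of $M_0$, and put $W=JxJ\,U_v$. We write $\approx$ for differences tending to zero. By Proposition \ref{state}(2), $\xi\approx xW\xi$, and hence also $\xi\approx x^*W^*\xi$. By Proposition \ref{state}(1), $xx^*\xi\approx\xi\approx x^*x\xi$. As $W$ commutes with $M_0$, it follows that $x\xi\approx W^*\xi$ and $x^*\xi\approx W\xi$. Therefore
\[
\ip{Yx\xi,\xi}\approx\ip{YW^*\xi,\xi}=\ip{Y\xi,W\xi}\approx\ip{xY\xi,\xi},
\]
which proves \eqref{eq:central}.

For $f\in\ell^\infty(\G)$, let $\pi(f)$ be the image of $1\otimes f\in\B(\LL)$ in the GNS representation, and extend $\pi$ normally to $\ell^\infty(\G)^{**}$. The range of $\pi$ commutes with $\DD$, with $J\DD J$ and with all $U_v$. The unitaries $u_g$ and $Ju_gJ$ implement left and right translations on it. Hence $\pi(f)\in\mathcal C$ whenever $f$ is right-invariant.

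View $(\ell^\infty(\G)/c_0(\G))^{**}$ as a direct summand of $\ell^\infty(\G)^{**}$. Applying \eqref{eq:central} to $Y=\pi(f)u_g^*$ and $x=u_g$, we see that the positive functional $f\mapsto\ip{\pi(f)\xi,\xi}$ is left-invariant on the right-invariant elements of this summand. By proper proximality it vanishes there. This means that $\pi(1_F)\xi\to\xi$ as the finite set $F$ increases to $\G$. Fix $F$ such that $P=\pi(1_F)$ satisfies $\|\xi-P\xi\|\le1/4$.

Let $u\in\U(A)$, and let $x\to u$ within the unit ball of $M_0$. By Proposition \ref{state}(3), $x\xi\approx R_u^*\xi$. Since $R_u\in\DD$ commutes with $P$, we get $\liminf\|Px\xi\|\ge3/4$, and so $\liminf\|PxP\xi\|\ge1/2$. On the other hand,
\[
\|PxP\xi\|\le\sum_{g\in FF^{-1}}\|\pi(1_{F\cap gF})\,x_gu_g\xi\|\le C^{1/2}\sum_{g\in FF^{-1}}\|x_g\|_2 .
\]
Thus $\sum_{g\in FF^{-1}}\|E_B(uu_g^*)\|_2\ge1/(2C^{1/2})$ for every $u\in\U(A)$. This is \eqref{eq:popa}.
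\end{proof}

By Propositions \ref{bmarker} and \ref{bprox} below, Theorem \ref{main} applies to every lattice in a building.

\begin{proof}[Proof of Corollary 1]
A Cartan subalgebra $A$ is regular and amenable, so $A\preceq_ML^\infty(X)$. By \cite[Theorem A.1]{Po1}, two Cartan subalgebras of a $\mathrm{II}_1$ factor related in this way are unitarily conjugate.
\end{proof}

\begin{proof}[Proof of Corollary 2]
Suppose that $A\subset M=B\vt L(\G)$ is a Cartan subalgebra. Then $A\preceq_MB$. Passing to relative commutants \cite[Lemma 3.5]{Va}, we get $\mathcal Z(B)\vt L(\G)\preceq_MA$. Hence $L(\G)$ has a type $\mathrm I$ direct summand, which is impossible because $\G$ is non-amenable.
\end{proof}

\begin{proof}[Proof of Corollary 3]
By Corollary 1, we may assume that the isomorphism carries $L^\infty(X)$ onto the amplification of $L^\infty(Y)$. It then comes from a stable orbit equivalence \cite{FM}. The formula for the Betti numbers follows from \cite{Ga}, and the last assertion is the case where the two actions coincide.
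\end{proof}

\section{Lattices in buildings}\label{sec:buildings}

Let $\G$ be a lattice in a thick, locally finite building $\BB$ of type $(W,I)$. We refer to \cite{AB,Da} for background. We write $\ell$ for the length on $W$, $\delta$ for the Weyl distance and $d$ for the gallery distance. Consecutive chambers of a gallery are required to be distinct.

If $W$ is finite, then so is $\G$, and both properties to be proved are trivial. Otherwise $\BB$ is the product of a finite building and of one whose Coxeter group has no finite irreducible component, and $\G$ is a lattice in the latter. So \emph{we assume that $W$ has no finite irreducible component}.

Two distinct walls of the Coxeter complex are called \emph{parallel} if the product of their reflections has infinite order. Each of them then lies on one side of the other.

\begin{lem}\label{block}
There is a word $\mathsf m$ in $I$, containing every letter, such that all powers of $\mathsf m$ are reduced and such that, for any words $u$ and $v$,
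\[
u\mathsf m\text{ and }\mathsf mv\text{ are reduced}\ \Longrightarrow\ u\mathsf mv\text{ is reduced}.
\]
\end{lem}

\begin{proof}
It suffices to find $\mathsf m$, containing every letter and with all powers reduced, such that
\begin{itemize}
\item[$(*)$] every wall is equal or parallel to a wall crossed by a given gallery of type $\mathsf m$.
\end{itemize}
Indeed, suppose that $u\mathsf m$ and $\mathsf mv$ are reduced and $u\mathsf mv$ is not. Then a gallery of type $u\mathsf mv$ in the Coxeter complex crosses some wall $Z$ in its $u$-part and again in its $v$-part, but not in its $\mathsf m$-part. By $(*)$, the $\mathsf m$-part crosses a wall $Z'$ parallel to $Z$. The $u$-part and the $v$-part lie on opposite sides of $Z'$, so they cannot both cross $Z$.

By concatenating words for the components, we may assume that $W$ is irreducible. If $W$ is affine, take a reduced word for a translation whose direction is parallel to no wall.

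Suppose that $W$ is not affine. Let $(\cdot,\cdot)$ be the bilinear form of its geometric representation. Two roots $\alpha,\beta$ have equal or parallel walls exactly when $|(\alpha,\beta)|\ge1$. The radical of the form contains no non-zero vector with non-negative coordinates. Otherwise the Perron--Frobenius theorem would make the form positive semidefinite, and $W$ would be affine.

Let $c$ be a word containing each letter exactly once. All its powers are reduced by \cite{Sp}. Consider the bi-infinite gallery of type $\cdots ccc\cdots$ through the chambers $c^k$, $k\in\mathbb Z$. Let $\Pi_n$ be the set of positive roots $\beta$ such that $|(\alpha,\beta)|<1$ for every root $\alpha$ whose wall is crossed between $c^{-n}$ and $c^n$.

The roots crossed between $1$ and $c$ form a basis, and a bounded set contains only finitely many roots \cite{HLR}. So if $\Pi_1$ were infinite, a limit of its normalized elements would be a non-zero non-negative vector in the radical. Hence $\Pi_1$ is finite.

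Suppose that $\beta\in\bigcap_n\Pi_n$. The gallery does not cross the wall of $\beta$, so all the roots $c^k\beta$ are positive, and they lie in $\bigcap_n\Pi_n$. They thus form a finite set, whose sum is a non-zero non-negative vector fixed by $c$. A vector fixed by $c$ is fixed by every simple reflection, because these alter different coordinates. So this vector lies in the radical, a contradiction. Therefore $\Pi_n=\emptyset$ for some $n$, and $\mathsf m=c^{2n}$ satisfies $(*)$.
\end{proof}

Fix such a word $\mathsf m$, of length $l$. A \emph{random gallery} of a given type, starting at a given chamber of $\BB$, is obtained by choosing each new chamber uniformly among the other chambers of the prescribed panel. A gallery of type $\mathsf m^k$ is divided into $k$ \emph{blocks} of type $\mathsf m$.

\begin{lem}\label{escape}
Let $z$ be any chamber and let $j\le k$. For a random gallery of type $\mathsf m^k$ from any starting chamber, with probability at least $1-(1-2^{-l})^j$, every move after the $j$-th block increases the gallery distance from $z$.
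\end{lem}

\begin{proof}
Consider a move of type $i$ from a chamber $c$ with $\delta(z,c)=u$. If $\ell(ui)>\ell(u)$, the new Weyl distance from $z$ is $ui$. Otherwise it is $u$, except for one choice of the new chamber, for which it is $ui$. Call this exceptional move a \emph{descent}. By thickness, each move is a descent with conditional probability at most $1/2$. So with the stated probability, one of the first $j$ blocks contains no descent.

Along such a block, the Weyl distance from $z$ changes from some $u$ to the Demazure product $u*\mathsf m$, that is, the product in the $0$-Hecke monoid. This product is associative, so it can also be computed by letting the letters of $u$ act on $\mathsf m$ from the left. Hence $u*\mathsf m$ has a reduced expression $u'\mathsf m$. By Lemma \ref{block}, $u'\mathsf m\,\mathsf m^r$ is reduced for all $r\ge0$. So every later move increases the distance from $z$.
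\end{proof}

\begin{prop}\label{bmarker}
The group $\G$ has a marker system.
\end{prop}

\begin{proof}
Choose $j$ with $(1-2^{-l})^j\le1/8$. Let $\mathcal W$ be the finite set of words obtained from $\mathsf m^{2j+1}$ by reversal and by automorphisms of $(W,I)$. Lemmas \ref{block} and \ref{escape} hold for the corresponding images of $\mathsf m$. Call a gallery with type in $\mathcal W$ a \emph{path}, and give a path $\omega$ the weight
\[
\mathrm w(\omega)=|\mathcal W|^{-1}\prod_\pi(|\pi|-1)^{-1},
\]
where $\pi$ runs over the panels crossed by $\omega$. The weights are invariant under $\G$ and under the reversal $\omega\mapsto\bar\omega$. The paths starting at a given chamber have total weight $1$.

Let $a_\omega$ and $b_\omega$ be the first and last chambers of the middle block of $\omega$. Say that a chamber $z$ is \emph{behind} $\omega$ if $d(z,b_\omega)=d(z,a_\omega)+l$. By Lemma \ref{escape}, for every $z$ and every starting chamber, the paths which have $z$ behind them have total weight at least $7/8$.

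Let $[z,z']$ denote the set of chambers lying on minimal galleries from $z$ to $z'$. A gallery is minimal exactly when its type is reduced. So Lemma \ref{block} shows that
\begin{equation}\label{eq:between}
z\text{ is behind }\omega\text{ and }z'\text{ is behind }\bar\omega\ \Longrightarrow\ a_\omega\in[z,z'].
\end{equation}

Intervals have polynomial growth. Indeed, $[z,z']$ lies in an apartment, and a chamber $a\in[z,z']$ is determined by the set of walls separating it from $z$. This is a lower set among the walls separating $z$ from $z'$, ordered by nesting. An antichain consists of pairwise intersecting walls, so its size is bounded by a number $\kappa$ depending only on $W$ \cite{NR}. By Dilworth's theorem, these walls split into at most $\kappa$ chains. Hence
\begin{equation}\label{eq:interval}
|\{a\in[z,z']:d(z,a)\le r\}|\le(r+1)^\kappa .
\end{equation}

Let $o_\alpha$ be representatives of the orbits of chambers, with stabilizers $\G_\alpha$, and put $\mathrm{vol}=\sum_\alpha|\G_\alpha|^{-1}$. Consider the quadruples $t=(\alpha,\beta,\gamma,\omega)$, where $\gamma\in\G$ and $\omega$ is a path from $o_\alpha$ to $\gamma o_\beta$. Give $t$ the mass
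\[
\frac{\mathrm w(\omega)}{\mathrm{vol}\cdot|\G_\alpha|\,|\G_\beta|}.
\]
This defines a probability measure, which is invariant under the involution $t\mapsto\bar t=(\beta,\alpha,\gamma^{-1},\gamma^{-1}\bar\omega)$. Let $\TT$ be a finite invariant set of quadruples of mass at least $7/8$, with the normalized measure $p$. Fix a chamber $o$, and put
\[
s_t=\gamma,\qquad F_t=\{g\in\G:g^{-1}o\text{ is behind }\omega\}.
\]
For each $g$, the quadruples with $g\in F_t$ have mass at least $7/8$, so those in $\TT$ have mass at least $3/4$. This proves condition (1) of Definition \ref{marker}.

For condition (2), suppose that $h=g\gamma k$ with $g\in F_t\cap S^r$ and $k^{-1}\in F_{\bar t}$. Then $g^{-1}o$ is behind $\omega$ and $\gamma ko$ is behind $\bar\omega$. By \eqref{eq:between}, $ga_\omega\in[o,ho]$. Moreover $d(o,ga_\omega)=O(r)$, and $a_\omega$ has finite stabilizer. So \eqref{eq:interval} bounds the number of such $g$ by a polynomial in $r$ which does not depend on $h$.
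\end{proof}

\begin{prop}\label{bprox}
The group $\G$ is properly proximal.
\end{prop}

\begin{proof}
Let $|\BB|$ be the Davis realization of $\BB$. It is a proper $\mathrm{CAT}(0)$ space on which $\G$ acts properly by isometries, and apartments embed isometrically in it \cite{Da}. Denote by $x_c$ the centre of a chamber $c$. The centres are coarsely dense.

As $g\to\infty$ with $h$ fixed, the points $gx_o$ and $ghx_o$ stay at bounded distance, so they have the same limits in the visual boundary $\partial|\BB|$. The orbit map therefore induces a left-equivariant unital $*$-homomorphism from $C(\partial|\BB|)$ into the right-invariant elements of $\ell^\infty(\G)/c_0(\G)$. It thus suffices to show that $\G$ preserves no probability measure $\nu$ on $\partial|\BB|$. Suppose that it does. Passing to a subgroup of finite index, we may assume that $\G$ preserves types.

If a move from $c$ to $c'$ increases the gallery distance from $z$, then it does not decrease the $\mathrm{CAT}(0)$ distance from $x_z$. Indeed, the three chambers lie in an apartment, where $x_{c'}$ is the reflection of $x_c$ in a wall separating $x_{c'}$ from $x_z$. Let $x_z$ tend to a boundary point $\eta$, with Busemann function $b_\eta$. By Lemma \ref{escape}, a random gallery $(c_n)$ of type $\mathsf m\mathsf m\cdots$ satisfies
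\[
\mathbb P\big(b_\eta(x_{c_{n+1}})<b_\eta(x_{c_n})\big)\to0\qquad(n\to\infty),
\]
uniformly in $\eta$ and in the starting chamber $c_0$. Hence the function
\[
f(c,c')=\int\max\{0,\,b_\eta(x_c)-b_\eta(x_{c'})\}\,d\nu(\eta),
\]
which is $\G$-invariant and bounded on adjacent pairs, satisfies $\E f(c_n,c_{n+1})\to0$ uniformly in $c_0$.

Now choose $c_0=o_\alpha$ with probability proportional to $|\G_\alpha|^{-1}$. The transition probabilities of each move are symmetric and $\G$-invariant, so every $c_n$ has the same law modulo $\G$ as $c_0$. Thus $\E f(c_n,c_{n+1})$ depends only on the type of the move. Every type occurs infinitely often, so $f$ vanishes on all adjacent pairs. Consequently, for $\nu$-almost every $\eta$, the function $b_\eta$ is constant on the centres of chambers. This is impossible, because Busemann functions are Lipschitz and unbounded.
\end{proof}

\begin{thebibliography}{CHH}

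\bibitem[AB]{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem[BCL]{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, \emph{J. Amer. Math. Soc.} 32 (2019).

\bibitem[BIP]{BIP} R. Boutonnet, A. Ioana and J. Peterson, Properly proximal groups and their von Neumann algebras, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem[CR]{CR} P.-E. Caprace and B. R\'emy, Simplicity and superrigidity of twin building lattices, \emph{Invent. Math.} 176 (2009).

\bibitem[CTY]{CTY} I. Chifan, K. Toyosawa and Z. Yang, Relative biexactness for relative hyperbolic groups and some applications, arXiv:2608.23991.

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988).

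\bibitem[Da]{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[FM]{FM} J. Feldman and C. C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras II, \emph{Trans. Amer. Math. Soc.} 234 (1977).

\bibitem[Ga]{Ga} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, \emph{Publ. Math. IH\'ES} 95 (2002).

\bibitem[Go]{Go} S. Gou\"ezel, Exponential bounds for random walks on hyperbolic spaces without moment conditions, \emph{Tunis. J. Math.} 4 (2022).

\bibitem[HLR]{HLR} C. Hohlweg, J.-P. Labb\'e and V. Ripoll, Asymptotical behaviour of roots of infinite Coxeter groups, \emph{Canad. J. Math.} 66 (2014).

\bibitem[HHL]{HHL} C. Horbez, J. Huang and J. L\'ecureux, Proper proximality in non-positive curvature, \emph{Amer. J. Math.} 145 (2023).

\bibitem[Io]{Io} A. Ioana, Cartan subalgebras of amalgamated free product $\mathrm{II}_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

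\bibitem[LSW]{LSW} J. L\'ecureux, M. de la Salle and S. Witzel, Strong property (T), weak amenability and $\ell^p$-cohomology in $\tilde A_2$-buildings, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem[NR]{NR} G. A. Niblo and L. D. Reeves, Coxeter groups act on $\mathrm{CAT}(0)$ cube complexes, \emph{J. Group Theory} 6 (2003).

\bibitem[OTY]{OTY} D. Osin, K. Toyosawa and Z. Yang, A paradoxical route from hyperbolic geometry to proper proximality, arXiv:2609.21896.

\bibitem[OP]{OP} N. Ozawa and S. Popa, On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra, \emph{Ann. of Math.} 172 (2010).

\bibitem[Po1]{Po1} S. Popa, On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants, \emph{Ann. of Math.} 163 (2006).

\bibitem[Po2]{Po2} S. Popa, Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups I, \emph{Invent. Math.} 165 (2006).

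\bibitem[PV1]{PV1} S. Popa and S. Vaes, Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of free groups, \emph{Acta Math.} 212 (2014).

\bibitem[PV2]{PV2} S. Popa and S. Vaes, Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups, \emph{J. Reine Angew. Math.} 694 (2014).

\bibitem[PW]{PW} W. Pusz and S. L. Woronowicz, Functional calculus for sesquilinear forms and the purification map, \emph{Rep. Math. Phys.} 8 (1975).

\bibitem[Re]{Re} B. R\'emy, Construction de r\'eseaux en th\'eorie de Kac--Moody, \emph{C. R. Acad. Sci. Paris} 329 (1999).

\bibitem[Sp]{Sp} D. E. Speyer, Powers of Coxeter elements in infinite groups are reduced, \emph{Proc. Amer. Math. Soc.} 137 (2009).

\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem[Va]{Va} S. Vaes, Explicit computations of all finite index bimodules for a family of $\mathrm{II}_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).

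\end{thebibliography}
\end{document}
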